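\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypo}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\code}{code}
\DeclareMathOperator{\poly}{poly}

\title{A Tight Lower Bound for Exact Fitting in Every Fixed Dimension}
\author{Claude}
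\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Exact Fitting problem asks for a hyperplane that contains as many as possible of $n$ given points in $\R^d$. It has long been known to be solvable in $O(n^d)$ time, whereas the reduction from $(d+1)$-SUM accounts for only about half of this exponent. We close the gap. For every fixed $d\ge 2$ and $\eps>0$, the Strong Exponential Time Hypothesis (SETH) rules out $O(n^{d-\eps})$ time, even for deciding whether $k$ of the points lie on a hyperplane, where $k$ is a large enough constant.
\begin{itemize}
\item It follows that computing the minimum distance of a linear code of length $n$ and fixed dimension $\kappa\ge3$, over $\Q$ or over a prime field of polynomial size, requires $n^{\kappa-1-o(1)}$ time under SETH. This is also tight.
\item Unconditionally, for every $d\ge2$, $\eps>0$ and large enough $k$, our construction gives $n$-point sets in $\R^d$ with no $k+1$ points on a hyperplane and at least $n^{d-\eps}$ hyperplanes through exactly $k$ points. Solymosi and Stojakovi\'c had constructed such sets in the plane.
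\end{itemize}
The main step removes the unintended hyperplanes from a colored instance. It uses a version of Behrend's construction for vectors of polynomials, in which a Gram matrix is fixed instead of a norm.
\end{abstract}

\section{Introduction}

Many problems on $n$ points in $\R^d$ can be solved in $O(n^d)$ time by building the dual hyperplane arrangement \cite{EOS86} and inspecting its vertices. A basic question in computational geometry is when this is necessary.

One of the simplest such problems is \emph{Exact Fitting}: find a hyperplane containing the largest number of input points. In the plane it asks for the largest collinear subset, and in space for the largest coplanar subset. Guibas, Overmars and Robert \cite{GOR96} gave an algorithm that improves on $O(n^d)$ when the optimal hyperplane contains many points. In the worst case the exponent is still $d$.

The classical evidence of hardness comes from the special case of \emph{affine degeneracy}, which asks whether $d+1$ of the points lie on a hyperplane. Erickson and Seidel \cite{ES95,Eri99} proved an $\Omega(n^d)$ lower bound for algorithms restricted to sidedness queries. For unrestricted algorithms, there are reductions from $3$SUM in the plane \cite{GO95} and from $(d+1)$-SUM in dimension $d$ \cite{Eri99}. These cannot give more than $n^{\lceil (d+1)/2\rceil}$, the cost of meet-in-the-middle. Moreover, Alman and Vassilevska Williams \cite{AV26} have refuted the $3$SUM hypothesis, and Chan, Itakura, Ma and Yu \cite{CIMY26a} have refuted the $k$-SUM hypothesis for all odd $k$. Works that need the full exponent $d$ for a related problem have assumed it for affine degeneracy \cite{EHM06,MOP26}. This leaves the following question.

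\begin{quote}\centering\em
Question 1: Does a standard hypothesis imply that Exact Fitting in $\R^d$ requires $n^{d-o(1)}$ time?
\end{quote}

A reduction has more room if it asks for $k\gg d$ points on a hyperplane, since each point can check a different constraint. It then faces a combinatorial obstacle. The natural constructions place the points on $k$ parallel lines and look for a hyperplane that crosses each line at an input point. A hyperplane that \emph{contains} one of the lines is far richer than this. Fischer's $k$-GeomBase problem \cite{Fis26a}, for example, excludes such solutions by definition. Exact Fitting allows every hyperplane, so a reduction must get rid of them while keeping nearly $n^d$ candidate solutions.

\begin{quote}\centering\em
Question 2: Can $n$ points in $\R^d$, with no $k+1$ on a hyperplane, have nearly $n^d$ hyperplanes through $k$ points?
\end{quote}

Solymosi and Stojakovi\'c \cite{SS13} answered Question 2 positively for $d=2$ and all $k\ge4$. For $k=d+1$, examples come from the group law on algebraic curves \cite{LS20}. We answer both questions positively in every fixed dimension, the second for large $k$.

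\subsection{Our Results}

\paragraph{Exact Fitting.} Our main theorem shows that the exponent $d$ is optimal under SETH.

\begin{theorem}\label{thm:main}
Assume SETH. For every $d\ge2$ and $\eps>0$ there is $k_0$ such that the following holds for every constant $k\ge k_0$. No $O(n^{d-\eps})$-time algorithm decides whether $k$ out of $n$ distinct points of $\Z^d$, with coordinates bounded by $n^{O(1)}$, lie on a common hyperplane. This remains true under the promise that no $k+1$ of them do.
\end{theorem}

The exponent in the bound on the coordinates depends on $d$, $\eps$ and $k$. The reduction is deterministic. For instance, finding the most coplanar points in $\R^3$ requires $n^{3-o(1)}$ time, while the reduction from $4$-SUM gives only $n^{2-o(1)}$. The theorem says nothing about the smallest threshold $k=d+1$.

The planar problem is the subject of the recent preprint \cite{Col26}. We have not compared our proof with the full text of that preprint, and we claim no priority for $d=2$. Our contribution is the case $d\ge3$.

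\paragraph{Minimum distance in fixed dimension.} The minimum distance of a linear code of dimension $\kappa$ can be found in $\tO(n^{\kappa-1})$ time: for each choice of $\kappa-2$ independent columns of the generator matrix, sort the other columns by their direction modulo the span of the chosen ones. This is essentially optimal.

\begin{corollary}\label{cor:code}
Assume SETH, and fix $\kappa\ge3$ and $\eps>0$. No $O(n^{\kappa-1-\eps})$-time algorithm computes the minimum Hamming weight of a nonzero vector in the row space of a $\kappa\times n$ matrix. This holds over $\Q$, for integer entries bounded by $n^{O(1)}$, and over $\F_p$, for a prime $p\le n^{O(1)}$ given in the input.
\end{corollary}

\paragraph{Point sets with many rich hyperplanes.} The same construction answers Question 2.

\begin{corollary}\label{cor:extremal}
For every $d\ge2$ and $\eps>0$, every sufficiently large $k$, and infinitely many $n$, there is a set of $n$ points in $\R^d$ with no $k+1$ points on a hyperplane and at least $n^{d-\eps}$ hyperplanes containing exactly $k$ points.
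\end{corollary}

In such a set every $k$-point hyperplane is spanned by its points, so there are at most $\binom nd$ of them.

\subsection{Technical Overview}

We reduce from finding a clique of size $r=d\rho$ in an $r$-partite $h$-uniform hypergraph with parts of size $N$, where $\rho\gg h$. The goal is to produce point sets of size roughly $N^\rho$. We work with $(d-1)$-dimensional flats in a space of dimension $\Theta(\log N)$, and project to $\R^d$ at the end.

\paragraph{Encoding a clique as a flat.} Give each part its own prime. By the Chinese remainder theorem, a vector in $\{0,\dots,m-1\}^D$ can store $\rho$ vertices as its residues modulo $\rho$ primes, where $m^D\approx N^\rho$. So $d$ vectors $w_0,\dots,w_{d-1}$ store a candidate clique. We represent the candidate by the graph of the affine map
\[
\tau\longmapsto w(\tau)=w_0+\textstyle\sum_{i=1}^{d-1}\tau_i(w_i-w_0).
\]
If $\tau$ is congruent to the $i$-th unit vector modulo a prime, then $w(\tau)\equiv w_i$ modulo that prime. Thus one value $w(\tau)$ reveals any $h$ prescribed vertices, for a suitable $\tau$ whose entries are below a product $K$ of $h$ primes. Above this $\tau$ we place only those points whose $h$ vertices form an edge. Since $K$ is a tiny power of $m$, each such \emph{fiber} has about $(Km)^D\approx N^{\rho+h}$ points. A flat that crosses every fiber at a point of the set yields a clique.

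\paragraph{Degenerate flats.} It remains to deal with flats that meet a fiber in more than one point. Following Behrend \cite{Beh46}, we could guess the norm of each $w(\tau)$ and restrict each fiber to a sphere. A line meets a sphere in at most two points, so this suffices for $d=2$. But a sphere in a three-dimensional flat can contain $\Omega(m)$ lattice points. We can afford only $K^{d-1}\ll m$ fibers, so for $d\ge4$ a degenerate flat may still beat the intended solution.

\paragraph{Polynomials in place of integers.} We let the entries of $\tau$ and of the $w_i$ be polynomials in a variable $\theta$, of degrees less than $b$ and $\rho b$ respectively. This hardly changes the exponent of the fiber size, and it makes $2^b$ fibers available while $m$ is only polynomial in $b$.

A vector of polynomials is a short sequence of integer vectors, namely its coefficients. We guess the whole Gram matrix of this sequence, which leaves only polylogarithmically many cases. Our key lemma shows that a flat of dimension $d-1$ over $\Q(\theta)$ contains only $\poly(b,m)$ vectors with a given Gram matrix. The number of fibers is exponential in $b$, so the degenerate flats now lose.

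\paragraph{Comparison with \cite{SS13}.} Solymosi and Stojakovi\'c place lattice points on concentric spheres and project them to the plane. Our construction has the same outline. The new ingredients are the polynomial entries and the Gram matrix lemma, which control flats of every dimension.

\subsection{Further Related Works}

Dudek, Gawrychowski and Starikovskaya \cite{DGS20} split instances into Behrend sets in order to reduce a colored problem to its uncolored version. Jin and Xu \cite{JX23} used this step in removing unintended additive relations from $3$SUM instances. Sets with few points on every low-dimensional flat have been studied in grids \cite{BK03} and over finite fields \cite{DL12}. We need more than one such set: the values $w(\tau)$ of an unknown solution must all land in the sets that we choose.

Chen \cite{Che20} used Chinese remaindering to prove SETH-hardness of geometric problems in low dimension. Our projection matrix is that of Gabizon and Raz \cite{GR08}, evaluated at a constant so that the coordinates stay short. The hyperclique hypothesis of \cite{LVW18} has been refuted \cite{Fis26b,CIMY26b}. We do not assume it, and use hypercliques only as an intermediate problem.

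\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes definitions. Section~\ref{sec:red} gives the reduction and proves Theorem~\ref{thm:main}. Section~\ref{sec:app} derives the two corollaries, and Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Write $[n]=\{1,\dots,n\}$. The notation $\tO$ hides polylogarithmic factors. Algorithms run on a word RAM with logarithmic word size and may be randomized with bounded error.

\subsection{Problem Definitions}

\begin{hypo}[SETH \cite{IP01}]
For every $\delta>0$ there is $h$ such that $h$-SAT on $\nu$ variables cannot be solved in $O(2^{(1-\delta)\nu})$ time.
\end{hypo}

\begin{definition}[$(h,r)$-Hyperclique]
The input consists of sets $V_1,\dots,V_r$ of size $N\ge2$ and, for every $h$-element set $E\subseteq[r]$, a set of edges $\cE_E\subseteq\prod_{j\in E}V_j$. A \emph{hyperclique} is a tuple $(v_1,\dots,v_r)$ with $(v_j)_{j\in E}\in\cE_E$ for every $E$. The task is to decide whether one exists.
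\end{definition}

The following reduction is standard.

\begin{lemma}\label{lem:sat}
For fixed $r\ge h$, $h$-SAT on $\nu$ variables reduces in $N^h\poly(\nu)$ time to $(h,r)$-Hyperclique with $N=2^{\lceil\nu/r\rceil}$.
\end{lemma}
\begin{proof}
Split the variables into $r$ groups of size $\lceil \nu/r\rceil$, adding unused variables if needed. Let $V_j$ be the set of assignments to group $j$. Put a tuple in $\cE_E$ if it satisfies all clauses whose variables lie in the groups indexed by $E$. Every clause is covered by some $E$, so the hypercliques are the satisfying assignments.
\end{proof}

\subsection{Vectors of Polynomials}

For $z\in\Z[\theta]^D$, let $z[a]\in\Z^D$ be the coefficient of $\theta^a$, so that $z=\sum_a z[a]\theta^a$. Define the box
\[
\cB(D,L,H)=\Big\{\textstyle\sum_{a=0}^{L-1}z[a]\theta^a \;:\; z[a]\in\{-H,\dots,H\}^D\Big\}.
\]
It has $(2H+1)^{LD}$ elements. We write $\langle x,y\rangle=\sum_c x_cy_c$ for the standard bilinear form, over $\Q$ or over the field $\Q(\theta)$.

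\begin{definition}[Gram matrix]
For $z\in\cB(D,L,H)$, let $G(z)$ be the $L\times L$ integer matrix with entries $\langle z[a],z[a']\rangle$, where $0\le a,a'<L$.
\end{definition}

The \emph{dimension} of a nonempty set $S\subseteq\Z[\theta]^D$ always means its affine dimension over $\Q(\theta)$, that is, the dimension of the $\Q(\theta)$-span of $S-S$.

\section{Reduction to Exact Fitting}\label{sec:red}

\begin{theorem}[Reduction from Hyperclique]\label{thm:red}
Fix integers $d\ge2$, $h\ge1$ and $\rho\ge h+1$, and let $r=d\rho$. For every sufficiently large constant $k$ there is a deterministic algorithm with the following behavior. Given an $(h,r)$-Hyperclique instance, it runs in $\tO(N^{\rho+h+3})$ time and outputs a list of $(\log N)^{O(1)}$ subsets of $\Z^d$. Each has $O(N^{\rho+h+3})$ points, with coordinates bounded by $N^{O(1)}$, and:
\begin{enumerate}[(a)]
\item no hyperplane contains more than $k$ points of a set in the list;
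\item if some hyperplane contains $k$ points of a set in the list, then there is a hyperclique;
\item the number of hyperplanes containing exactly $k$ points, summed over the list, is at least the number of hypercliques.
\end{enumerate}
\end{theorem}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\eps<1$. Let $h$ be given by SETH for $\delta=\eps/(3d)$. Set $\rho=\lceil 2d(h+3)/\eps\rceil$ and $r=d\rho$, and let $k$ be large enough for Theorem~\ref{thm:red}. Suppose that the problem in Theorem~\ref{thm:main} can be solved in $O(n^{d-\eps})$ time.

Given an $h$-SAT instance on $\nu$ variables, apply Lemma~\ref{lem:sat} and then Theorem~\ref{thm:red}. By (b) and (c), the formula is satisfiable if and only if some output set has $k$ points on a hyperplane. We test sets with fewer than $N$ points by brute force, in $O(N^{d+1})$ time each. Every other set has coordinates polynomial in its size and satisfies the promise by (a). On these sets we run the assumed algorithm, with repetitions to reduce the error.

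Since $d-\eps\ge1$ and $d+1\le\rho$, the total time is $\tO(N^{(\rho+h+3)(d-\eps)})$. The exponent satisfies
\[
(\rho+h+3)(d-\eps)\le d\rho-\eps\rho+d(h+3)\le d\rho-\frac{\eps\rho}{2}=r\Big(1-\frac{\eps}{2d}\Big).
\]
The time is therefore $2^{(1-\eps/(2d))\nu}\poly(\nu)=O(2^{(1-\delta)\nu})$, which contradicts SETH.
\end{proof}

\subsection{Overview}

The proof of Theorem~\ref{thm:red} rests on two lemmas. The first says that fixing the Gram matrix leaves few vectors on any flat. Its bound is polynomial in $L$ and $H$ and does not depend on $D$.

\begin{lemma}[Gram matrix lemma]\label{lem:gram}
Let $S\subseteq\cB(D,L,H)$ have dimension at most $t$, and suppose that $G(z)$ is the same for all $z\in S$. Then
\[
|S|\le\big(L(2H+1)^t\big)^t .
\]
\end{lemma}

The second takes us from vectors of polynomials to points of $\Z^d$.

\begin{lemma}[Projection]\label{lem:proj}
Fix $d,L,H$. For every $D'$ there is a map $\Phi\colon\cB(D',L,H)\to\Z^d$, computable in $\poly(D')$ time and with coordinates bounded by $2^{O(D')}$, such that:
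\begin{enumerate}[(i)]
\item $\Phi$ is injective;
\item a nonempty set $S\subseteq\cB(D',L,H)$ has dimension at most $d-1$ if and only if $\Phi(S)$ lies on a hyperplane of $\R^d$.
\end{enumerate}
\end{lemma}

Sections~\ref{sec:constr} and~\ref{sec:analysis} prove Theorem~\ref{thm:red} from these lemmas. The lemmas themselves are proved in Sections~\ref{sec:gram} and~\ref{sec:proj}.

\subsection{Construction of the Point Sets}\label{sec:constr}

\paragraph{Parameters.} Set
\begin{gather*}
b=\lceil\log_2k\rceil,\qquad B=\rho b,\qquad L=B+b,\qquad P=b^2,\qquad K=(2P)^h,\qquad m=(2P)^\rho,\\
H=dbKm,\qquad s=\big(L(2H+1)^{d-1}\big)^{d-1},\qquad q=\lceil k^{1/(d-1)}\rceil .
\end{gather*}
None of these depends on $N$. As $k$ grows with $d,h,\rho$ fixed, all of them except $q$ are polylogarithmic in $k$. Hence, for sufficiently large $k$:
\begin{enumerate}[(P1)]
\item the interval $[P,2P]$ contains $r$ distinct primes $p_1,\dots,p_r$, by the prime number theorem;
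\item $2H+1\le 3db\,2^{\rho+h}P^{\rho+h}\le P^{\rho+h+1}$;
\item $K\le q\le 2^b$ and $K^{d-1}\le k$;
\item $s\,q^{d-2}<k$.
\end{enumerate}
Let $D=\lceil\log N/(B\log P)\rceil=O(\log N)$ and $\cB=\cB(D,L,H)$. By (P2), $L/B=1+1/\rho$ and $\rho\ge h+1$,
\begin{equation}\label{eq:size}
|\cB|\le P^{(\rho+h+1)LD}=O\big(N^{(\rho+h+1)(1+1/\rho)}\big)=O(N^{\rho+h+3}).
\end{equation}

\paragraph{The base of the fibers.} Choose a set $\Lambda$ of $q$ polynomials of degree less than $b$ with coefficients in $\{0,\dots,K-1\}$, including the constants $0,\dots,K-1$. Then choose $T$ with
\[
\{0,\dots,K-1\}^{d-1}\subseteq T\subseteq\Lambda^{d-1}\qquad\text{and}\qquad|T|=k .
\]
Both choices are possible by (P3) and $q^{d-1}\ge k$. Let $\e_0=0$, and let $\e_1,\dots,\e_{d-1}$ be the unit vectors of $\Z^{d-1}$. All of them lie in $T$. For $w=(w_0,\dots,w_{d-1})$ with $w_i\in\Z[\theta]^D$, and for $\tau\in T$, define
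\[
w(\tau)=w_0+\sum_{i=1}^{d-1}\tau_i\,(w_i-w_0).
\]
In particular $w(\e_i)=w_i$.

\paragraph{Encoding the vertices.} There are $p_j^{BD}\ge N$ vectors in $\F_{p_j}[\theta]^D$ of degree less than $B$. Let $\code_j$ map $V_j$ injectively to these vectors, by writing the index of a vertex in base $p_j$. The vertex from $V_j$ will be stored in $w_{o(j)}$, where $o(j)=\lfloor(j-1)/\rho\rfloor$. So each $w_i$ stores $\rho$ vertices.

For every $h$-element set $E\subseteq[r]$, the Chinese remainder theorem gives $\tau^E\in\{0,\dots,K-1\}^{d-1}$ with $\tau^E\equiv\e_{o(j)}\pmod{p_j}$ for all $j\in E$. For every $w$ we then have
\begin{equation}\label{eq:read}
w(\tau^E)\equiv w_{o(j)}\pmod{p_j}\qquad\text{for all }j\in E .
\end{equation}
We say that $z\in\cB$ \emph{passes} $E$ if there is an edge $(v_j)_{j\in E}\in\cE_E$ with $z\bmod p_j=\code_j(v_j)$ for all $j\in E$. This can be tested by decoding the residues and looking up the edge.

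\paragraph{Guessing the Gram matrices.} Suppose that every $w_i$ has degree less than $B$. Let $\Gamma(w)$ be the $dB\times dB$ matrix of inner products of the coefficient vectors $w_i[a]$, for $0\le i<d$ and $0\le a<B$. Each of the $L$ coefficient vectors of $w(\tau)$ is an integer linear combination of the $w_i[a]$, with weights that depend only on $\tau$. Collecting these weights in an $L\times dB$ matrix $C_\tau$, we get
\begin{equation}\label{eq:gram}
G(w(\tau))=C_\tau\,\Gamma(w)\,C_\tau^{\mathsf T}.
\end{equation}

\begin{definition}[The point sets]\label{def:sets}
For every $dB\times dB$ matrix $\Gamma$ with entries in $\{0,\dots,Dm^2\}$, let $Y_\Gamma$ consist of all pairs $(\tau,z)\in T\times\cB$ such that
\begin{enumerate}[(1)]
\item $G(z)=C_\tau\Gamma C_\tau^{\mathsf T}$, and
\item $z$ passes every $E$ with $\tau^E=\tau$.
\end{enumerate}
We view $Y_\Gamma$ as a subset of $\cB(d-1+D,L,H)$. The algorithm outputs the sets $X_\Gamma=\Phi(Y_\Gamma)$, with $\Phi$ from Lemma~\ref{lem:proj}.
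\end{definition}

There are $(Dm^2+1)^{(dB)^2}=(\log N)^{O(1)}$ matrices $\Gamma$. For each one we scan $T\times\cB$, spending polylogarithmic time per element. Together with \eqref{eq:size} and Lemma~\ref{lem:proj}, this gives the bounds on time, size and coordinates in Theorem~\ref{thm:red}.

\subsection{Analysis of the Flats}\label{sec:analysis}

\begin{claim}[Completeness]\label{cl:complete}
Every hyperclique gives a matrix $\Gamma$ and a $k$-element subset of $Y_\Gamma$ of dimension $d-1$. Different hypercliques give different subsets.
\end{claim}
\begin{proof}
Let $(v_1,\dots,v_r)$ be a hyperclique. Apply the Chinese remainder theorem to each coefficient to obtain $w_0,\dots,w_{d-1}$, of degree less than $B$ and with coefficients in $\{0,\dots,m-1\}$, such that
\[
w_{o(j)}\bmod p_j=\code_j(v_j)\qquad\text{for all }j\in[r].
\]
The entries of $\Gamma=\Gamma(w)$ lie in $\{0,\dots,Dm^2\}$.

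For $\tau\in T$, the vector $w(\tau)$ has degree less than $L$, and its coefficients have absolute value at most $m+(d-1)bKm\le H$. So $w(\tau)\in\cB$. The pair $(\tau,w(\tau))$ satisfies condition (1) of Definition~\ref{def:sets} by \eqref{eq:gram}, and condition (2) by \eqref{eq:read}.

These $k$ pairs lie on the graph of an affine map on $\Q(\theta)^{d-1}$. They include the pairs $(\e_i,w_i)$, so they have dimension exactly $d-1$ and determine the hyperclique.
\end{proof}

\begin{claim}[Soundness]\label{cl:sound}
Let $S\subseteq Y_\Gamma$ have dimension at most $d-1$. Then $|S|\le k$, and if $|S|=k$ there is a hyperclique.
\end{claim}
\begin{proof}
Let $\pi(\tau,z)=\tau$. There are two cases.

\emph{Case 1: $\pi(S)$ has dimension less than $d-1$.} Then $\pi(S)$ satisfies a nontrivial affine equation over $\Q(\theta)$, which determines one coordinate of $\tau$ from the other $d-2$. Hence $|\pi(S)|\le q^{d-2}$. For each $\tau$, the set $\{z:(\tau,z)\in S\}$ has dimension at most $d-1$, and its elements have a common Gram matrix. It has at most $s$ elements by Lemma~\ref{lem:gram}. So $|S|\le s\,q^{d-2}<k$ by (P4).

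\emph{Case 2: $\pi(S)$ has dimension $d-1$.} Then $\pi$ maps the affine hull of $S$ onto $\Q(\theta)^{d-1}$. The hull has dimension at most $d-1$, so this map is a bijection, and the hull is the graph of an affine map. In particular $|S|\le|T|=k$.

Suppose $|S|=k$, so that $S$ has a point $(\tau,z_\tau)$ for every $\tau\in T$. Put $w_i=z_{\e_i}\in\Z[\theta]^D$. An affine map is determined by its values at $\e_0,\dots,\e_{d-1}$, so $z_\tau=w(\tau)$ for all $\tau\in T$. For each $E$, the vector $w(\tau^E)$ passes $E$. By \eqref{eq:read}, there is thus an edge $(v_j^E)_{j\in E}\in\cE_E$ with
\[
\code_j(v_j^E)=w_{o(j)}\bmod p_j\qquad\text{for all }j\in E.
\]
The right side does not depend on $E$, and $\code_j$ is injective. So $v_j^E$ is a single vertex $v_j$ for all $E\ni j$, and $(v_1,\dots,v_r)$ is a hyperclique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
By Lemma~\ref{lem:proj}, the subsets of $X_\Gamma$ that lie on a hyperplane correspond bijectively, with the same sizes, to the subsets of $Y_\Gamma$ of dimension at most $d-1$. So Claim~\ref{cl:sound} gives (a) and (b). By Claim~\ref{cl:complete}, each hyperclique gives its own $k$-element subset of some $X_\Gamma$ lying on a hyperplane. By (a), two different $k$-element subsets of the same $X_\Gamma$ cannot lie on the same hyperplane. This gives (c).
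\end{proof}

\subsection{Vectors with a Common Gram Matrix}\label{sec:gram}

We split the set according to the first coefficient in which its elements differ. The point is that all but one of the resulting classes have smaller dimension.

\begin{claim}\label{cl:split}
Let $S\subseteq\cB(D,L,H)$ have dimension exactly $t\ge1$, and suppose that its elements have a common Gram matrix. Let $a$ be the smallest index such that $z[a]$ is not constant on $S$. Partition $S$ into classes according to $z[a]$. Then there are at most $(2H+1)^t$ classes, and at most one of them has dimension $t$.
\end{claim}
\begin{proof}
Let $W$ be the $\Q(\theta)$-span of $S-S$. For $z,z'\in S$, the vector $(z-z')/\theta^a$ lies in $W$, has polynomial entries, and takes the value $z[a]-z'[a]$ at $\theta=0$. If $t+1$ of these values were linearly independent, then some $(t+1)\times(t+1)$ minor of the corresponding vectors of $W$ would be nonzero at $\theta=0$. This is impossible, as $\dim W=t$. So the vectors $z[a]$ lie in an affine subspace of $\Q^D$ of dimension at most $t$. A point of that subspace is determined by a fixed set of at most $t$ coordinates, which gives the bound $(2H+1)^t$.

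Now consider a class of dimension $t$, on which $z[a]=y$. If $z,z'$ belong to this class, then for every $a'$,
\[
\langle z[a'],y\rangle=G(z)_{a'a}=G(z')_{a'a}=\langle z'[a'],y\rangle .
\]
Multiplying by $\theta^{a'}$ and summing gives $\langle z-z',y\rangle=0$. The differences within the class span a $t$-dimensional subspace of $W$, which must be $W$ itself. So $y$ is orthogonal to $W$.

Suppose that two classes, with values $y\ne y'$, both have dimension $t$. Then $y-y'$ is orthogonal to $W$. Take $z$ in the first class and $z'$ in the second. Since $z-z'\in W$, the polynomial $\langle z-z',y-y'\rangle$ is zero. But its coefficient of $\theta^a$ is $\langle y-y',y-y'\rangle>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gram}]
Write $f(t)=(L(2H+1)^t)^t$, which is increasing in $t$. We use induction on $t$. A set of dimension $0$ has one element, so assume that $S$ has dimension exactly $t\ge1$.

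Apply Claim~\ref{cl:split} to $S$ and set aside all classes of dimension less than $t$. If a class of dimension $t$ remains, apply the claim to that class, and continue in the same way. The index $a$ increases in every round, so after at most $L$ rounds all of $S$ has been set aside. Each round sets aside at most $(2H+1)^t$ classes, and each of these has at most $f(t-1)$ elements by induction. Hence $|S|\le L(2H+1)^tf(t-1)\le f(t)$.
\end{proof}

\subsection{Projection to $d$ Dimensions}\label{sec:proj}

\begin{proof}[Proof of Lemma~\ref{lem:proj}]
Let
\[
C_1=d!\,(2HL)^d,\qquad M=C_1+2,\qquad C_2=d!\,(2HLM^L)^d .
\]
Choose an integer $\alpha\ge2$ large enough that
\begin{equation}\label{eq:alpha}
(1-1/\alpha)^{d^2}>C_2\big((1-1/\alpha)^{-d}-1\big).
\end{equation}
These constants do not depend on $D'$. Let $A$ be the $d\times D'$ matrix with $A_{ij}=\alpha^{ij}$. Define $\Phi(y)=A\cdot y|_{\theta=M}$. The bounds on time and coordinates are immediate.

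\begin{claim}\label{cl:rank}
Let $t\in[d]$, and let $V$ be a $D'\times t$ matrix of rank $t$ over $\Q(\theta)$ whose columns are differences of elements of $\cB(D',L,H)$. Let $A^{(t)}$ consist of the first $t$ rows of $A$. Then $A^{(t)}\cdot V|_{\theta=M}$ is nonsingular.
\end{claim}
\begin{proof}
Some $t\times t$ minor of $V$ is a nonzero integer polynomial. Its coefficients have absolute value at most $C_1$, so by Cauchy's bound $M$ is not a root. Hence $U=V|_{\theta=M}$ has rank $t$. Its $t\times t$ minors are integers of absolute value at most $C_2$.

For a set of rows $R=\{j_1<\dots<j_t\}$, let $U_R$ be the corresponding submatrix of $U$, and call $R$ a \emph{basis} if $\det U_R\ne0$. For $l\in[t]$, let $j_l^*$ be the largest $j$ such that rows $j,\dots,D'$ of $U$ have rank at least $t-l+1$. Then $j_1^*<\dots<j_t^*$, and row $j_l^*$ is not in the span of the later rows. So $R^*=\{j_1^*,\dots,j_t^*\}$ is a basis. Every basis satisfies $j_l\le j_l^*$ for all $l$, because its rows $j_l,\dots,j_t$ are independent.

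Let $A^{(t)}_R$ consist of the columns of $A^{(t)}$ indexed by $R$, and put $\sigma(R)=\sum_l l\,j_l$. The Vandermonde formula gives
\[
\det A^{(t)}_R=\prod_l\alpha^{j_l}\prod_{l<l'}(\alpha^{j_{l'}}-\alpha^{j_l}),
\qquad\text{so}\qquad
(1-1/\alpha)^{d^2}\alpha^{\sigma(R)}\le\det A^{(t)}_R\le\alpha^{\sigma(R)} .
\]
A basis $R\ne R^*$ is determined by the nonzero vector of nonnegative integers $(j_l^*-j_l)_{l\in[t]}$, and $\sigma(R^*)-\sigma(R)\ge\sum_l(j_l^*-j_l)$. Summing geometric series,
\[
\sum_{\text{bases }R\ne R^*}\alpha^{\sigma(R)}\le\alpha^{\sigma(R^*)}\big((1-1/\alpha)^{-d}-1\big).
\]
By the Cauchy--Binet formula, $\det(A^{(t)}U)=\sum_R\det A^{(t)}_R\det U_R$. Since $1\le|\det U_R|\le C_2$ for every basis, \eqref{eq:alpha} shows that the term of $R^*$ is larger in absolute value than all other terms together.
\end{proof}

The case $t=1$ of the claim gives (i). For (ii), suppose first that $S$ has dimension at least $d$. The case $t=d$ shows that $\Phi(S)$ contains $d+1$ affinely independent points, so it does not lie on a hyperplane. If instead $S$ has dimension at most $d-1$, then all $d\times d$ minors formed from differences of elements of $S$ vanish identically, and in particular at $\theta=M$. So these differences have rank at most $d-1$ after the substitution, and also after multiplication by $A$. Hence $\Phi(S)$ lies on a hyperplane.
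\end{proof}

\section{Applications}\label{sec:app}

\subsection{Minimum Distance in Fixed Dimension}

\begin{proof}[Proof of Corollary~\ref{cor:code}]
Let $d=\kappa-1$, and let $X\subseteq\Z^d$ be an $n$-point instance from Theorem~\ref{thm:main}. Form the $\kappa\times n$ matrix with columns $(1,x)$ for $x\in X$. A set of columns has rank less than $\kappa$ if and only if the corresponding points lie on a hyperplane. If the whole matrix has rank less than $\kappa$, then all points lie on a hyperplane and we are done.

Otherwise, the nonzero vectors in the row space correspond to the nonzero linear forms on $\Q^\kappa$. So the minimum weight equals $n$ minus the largest size of a set of columns of rank less than $\kappa$. It therefore determines the largest number of points on a hyperplane.

For finite fields, note that all $\kappa\times\kappa$ minors are bounded by $n^{O(1)}$. By random sampling, find a prime $p\le n^{O(1)}$ that exceeds this bound. The same sets of columns have rank less than $\kappa$ over $\F_p$ as over $\Q$, so the same argument applies.
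\end{proof}

\subsection{Point Sets with Many Rich Hyperplanes}

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
We may assume $\eps<1$. Take $h=1$ and $\rho\ge2$ with $d\rho/(\rho+4)>d-\eps$. Apply Theorem~\ref{thm:red} to the instance in which all edges are present, which has $N^{d\rho}$ hypercliques. By (c), some output set has at least $N^{d\rho}/(\log N)^{O(1)}$ hyperplanes containing exactly $k$ of its points. By (a), no hyperplane contains more. The set has $n=O(N^{\rho+4})$ points, so for large $N$ the number of these hyperplanes is at least $n^{d-\eps}$. This number tends to infinity with $N$, and hence so does $n$.
\end{proof}

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Our threshold $k$ grows as $\eps$ tends to zero. What is the complexity of affine degeneracy, the case $k=d+1$, for a given $d$?
\item The reduction distinguishes $k$ points on a hyperplane from $k-1$. Does a constant-factor approximation of Exact Fitting also require $n^{d-o(1)}$ time?
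\item For $d\ge3$, is there a single $k>d+1$ for which Corollary~\ref{cor:extremal} holds with $n^{d-o(1)}$ hyperplanes? In the plane every $k\ge4$ works \cite{SS13}.
\end{enumerate}

\end{document}
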